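\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheoremstyle{citing}{3pt}{3pt}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}\newtheorem*{citing}{}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{miniremark}[theorem]{}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\half}{\mathbb{H}}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Second order rectifiability of the top singular stratum\\ of integral varifolds}
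\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The set of points at which an integral $n$ varifold has no planar tangent cone
is shown to be $n-1$ rectifiable of class $\mathcal C^2$ if the varifold is
stationary, and of class $\mathcal C^{1,1-1/p}$ if its mean curvature belongs to
$L^p$, $n<p<\infty$. The latter exponent is optimal. Multiplicity and codimension
are arbitrary, and neither stability nor minimality is assumed.
\end{abstract}

\section*{Introduction}
Decay estimates for height and tilt describe an integral $n$ varifold to second
order at $\HH^n$ almost all of its points. They give no information on the
junctions along which several sheets meet, since these form a set of dimension
$n-1$. The present paper develops the corresponding theory for the junctions.

\paragraph{Basic definitions.}
Throughout, $m,n\in\N$, $n\ge2$, $U$ is open in $\R^{n+m}$, and $\mu$ is an
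integral $n$ varifold in $U$, identified with its weight measure. It satisfies
$(H_p)$ if, for some $H\in L^p_{\rm loc}(\mu,\R^{n+m})$,
\[
 \int\Div_\mu\eta\ud\mu=-\int H\cdot\eta\ud\mu
 \quad\text{for }\eta\in C^1_c(U,\R^{n+m}).\tag{$H_p$}
\]
Planes are identified with their orthogonal projections. In an integral with
respect to $\mu$ the variable is $\xi$, and $S=T_\xi\mu$, $v^\perp=S^\perp(v)$.
Let $\mu_{a,r}(A)=r^{-n}\mu(a+rA)$. If $p>n$, the limits of $\mu_{a,r}$ along
sequences $r\downarrow0$ are stationary integral cones, the tangent cones at $a$.
The \emph{top singular stratum} is
\[
 \Sigma(\mu)=\{a\in\spt\mu:\text{no tangent cone at $a$ is a multiple of a plane}\}.
\]
An \emph{open book} with \emph{spine} $L\in G(n+m,n-1)$ is a varifold
\[
 C=\sum_{j=1}^JQ_j\,\HH^n\llcorner\big(L+[0,\infty)\omega_j\big),\qquad
 \sum_{j=1}^JQ_j\omega_j=0,
\]
where $J\ge3$, $Q_j\in\N$, and the $\omega_j$ are distinct unit vectors in
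$L^\perp$. The half planes are its \emph{pages}. With $\tau_L=|S^\perp\circ L|$,
let
\[
 E(a,r,L)=r^{-n}\int_{B_r(a)}r^{-2}|(\xi-a)^\perp|^2+\tau_L^2\ud\mu,\qquad
 E(a,r)=\min_LE(a,r,L).
\]
This excess vanishes on every open book with spine $a+L$. A set is \emph{$k$
rectifiable} of a given class if countably many $k$ dimensional submanifolds of
that class cover $\HH^k$ almost all of it.

\paragraph{Known results.}
Brakke \cite{Br} proved decay of height and tilt at $\mu$ almost all points. Menne
\cite{Me10} related the two by a Sobolev Poincar\'e inequality, and in
\cite{Me13} proved that every integral varifold of locally bounded first variation
is $n$ rectifiable of class $\mathcal C^2$. Stationary integral varifolds are $n$
rectifiable of class $\mathcal C^\infty$ by Brena, De Lellis and Franceschini
\cite{BDF}. By OpenAI \cite{O1,O2} their singular set is $\HH^n$ null and in fact
has dimension at most $n-1$.

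For $\Sigma(\mu)$, the general result is due to Naber and Valtorta \cite{NV}. If
$H$ is bounded, then $\Sigma(\mu)$ is $n-1$ rectifiable of class $\mathcal C^1$,
and at $\HH^{n-1}$ almost all of its points the tangent cones share a spine.
Estimates of class $\mathcal C^{1,\alpha}$ near open books have been obtained
under further hypotheses: multiplicity one in Simon \cite{Si93}, stability in
codimension one with a structural condition in Minter and Wickramasekera
\cite{MW}, and minimality modulo $q$ in \cite{DHMSS,DMS}. Once the varifold is
known to consist of $\mathcal C^{1,\alpha}$ sheets with a common boundary, higher
regularity follows from \cite{KNS,Kr}. See \cite{HS} for cylindrical cones of
multiplicity one.

\paragraph{Problem.}
Is $\Sigma(\mu)$ rectifiable of higher order without any such hypothesis? If so,
how does the order depend on $p$?

\paragraph{Results of the present paper.}
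Both questions are answered by the following theorems.
\begin{citing}[Theorem \ref{thm:A}]
Suppose $n<p<\infty$, $\alpha=1-1/p$, and $\mu$ satisfies $(H_p)$. Then the
following two statements hold:
\begin{enumerate}
\item At $\HH^{n-1}$ almost every $a\in\Sigma(\mu)$ there is a unique tangent
cone $C_a$. It is an open book, with spine $L_a$ say, and as $r\downarrow0$
\[
 E(a,r,L_a)+r^{-n-2}\int_{B_r(a)}\dist(\xi-a,\spt C_a)^2\ud\mu=o(r^{2\alpha}).
\]
\item $\Sigma(\mu)$ is $n-1$ rectifiable of class $\mathcal C^{1,\alpha}$.
\end{enumerate}
\end{citing}
Neither statement holds with a larger $\alpha$, see Remark \ref{rem:sharp}.
\begin{citing}[Theorem \ref{thm:B}]
Suppose $\mu$ is stationary or, more generally, satisfies $(H_\infty)$ with
$H(\xi)=\mathbf h(\xi,T_\xi\mu)$ for a locally Lipschitzian function $\mathbf h$.
Then $\Sigma(\mu)$ is $n-1$ rectifiable of class $\mathcal C^2$.
\end{citing}
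This includes varifolds stationary in a submanifold of $\R^{n+m}$ of class
$\mathcal C^3$. Singular points which admit a planar tangent cone are not treated
here.

\paragraph{Method of proof.}
A page of multiplicity $Q>1$ may approximate sheets which separate at arbitrarily
small angles and are joined by necks. No graphical description of $\mu$ is
therefore used. Instead, tilt is measured against the foliation by all half
planes bounded by $L$. A counting argument in the spirit of the approximation
lemma of \cite[Section 2]{Me10} then shows that the density ratio differs from a
half integer by at most a multiple of $E$. Conversely, $E$ is bounded by the
decrease of the density ratios at $n$ points of $\Sigma(\mu)$. Hole filling turns
these two facts into decay with a small exponent.

In a blow-up, this decay gives vanishing Cauchy data at the spine for the
separation of the sheets in each page. Unique continuation removes the separation,
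and what remains is harmonic up to the spine. This yields the optimal exponent.
Finally, the centre of mass of $\mu$ satisfies a mean value identity with an error
quadratic in the tilt. It is therefore more regular than the pages are known to
be, and it locates the junction to second order.

The unique continuation rests on a one sided comparison of mass and tilt. For
stationary varifolds this is the signed excess theorem of \cite[Theorem 3.1]{O1}.
Its use on limit measures, together with a positive semidefinite block inequality,
is taken from \cite{O1,O2}. A different proof of a qualitative version, which
allows mean curvature, is given here. The last test field in Lemma
\ref{lem:integer}, the idea of Lemma \ref{lem:simon} and the reflection argument
in Lemma \ref{lem:step} go back to \cite{Si93}. The second moment estimate in
Lemma \ref{lem:rect} follows \cite{NV}.

\paragraph{Organisation of the paper.}
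Section \ref{s:mass} contains the counting estimates and Section \ref{s:signed}
the comparison of mass and tilt. Decay with a small exponent is proved in Section
\ref{s:power} and improved in Section \ref{s:blow}. The theorems are proved in
Section \ref{s:main}.

\paragraph{Additional notation.}
The push forward of a measure $\phi$ by $\pi$ is $\pi(\phi)$. The symbol
$\lesssim$ hides a constant depending on $m,n,p$, on upper mass bounds, and on
data declared fixed, but never on scales or indices of sequences. From now on
$n<p<\infty$, and all varifolds are integral and satisfy $(H_p)$.

\section{Mass and tilt}\label{s:mass}
In this section the projected mass of $\mu$ is compared with an integer multiple
of Lebesgue measure, for a flat and for a polar projection.

\begin{miniremark}\label{mono}
Let $h(a,r)=r^{1-n/p}\|H\|_{L^p(\mu\llcorner B_r(a))}$. The monotonicity formula
\cite[\S17]{Si83} bounds mass ratios from above in terms of the mass and $h$ in a
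larger ball, and from below at points of $\spt\mu$ when $h$ is small. In
particular, supports converge in all limits of varifolds taken below.

Let $\psi(t)=c\,(1-t)_+^4$ with $\int_{\R^n}\psi(|x|^2)\ud x=1$, and
$\Theta(a,r)=r^{-n}\int\psi(|\xi-a|^2/r^2)\ud\mu$. Recall that $H=H^\perp$ by
\cite[5.8]{Br}. Testing with $\psi(|\xi-a|^2/r^2)(\xi-a)$ gives
\[
 r\partial_r\Theta(a,r)=r^{-n}\int-2\psi'r^{-2}|(\xi-a)^\perp|^2
 +\psi\,(\xi-a)^\perp\cdot H\ud\mu .
\]
As $\psi^2/|\psi'|$ is bounded, there is locally a number $\Gamma_0$ such that
\[
 W(a,r)=\Theta(a,r)-\theta^n(\mu,a)+\Gamma_0\int_0^rh(a,s)^2\frac{\mathrm ds}s
\]
is nondecreasing in $r$, $W(a,0+)=0$, and
\begin{equation}\label{drop}
 r^{-n-2}\int_{B_{2r}(a)}|(\xi-a)^\perp|^2\ud\mu\lesssim
 D(a,r):=W(a,8r)-W(a,4r).
\end{equation}
Note that $\int_0^rh(a,s)^2\ud s/s\lesssim h(a,r)^2$.
\end{miniremark}

\begin{miniremark}
In the \emph{flat case}, $T\in G(n+m,n)$, $\xi=y+z$ with $y\in T$,
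$z\in T^\perp$, and $\pi(\xi)=y$, $R(\xi)=T$. In the \emph{polar case},
$L\in G(n+m,n-1)$, $\xi=x+y$ with $x\in L^\perp$, $y\in L$, and
\[
 \pi(\xi)=(|x|,y),\qquad R(\xi)=L\oplus\R x\quad\text{for }x\ne0.
\]
The first coordinate on $\half=(0,\infty)\times L$ is called $\rho$. Lemmas
\ref{lem:count} and \ref{lem:defect} concern only balls $B_r(c)\subset\half$ with
$r\le\rho(c)/2$. In both cases $\mu$ is assumed to be defined on the full preimage
of the balls considered.

Let $\sigma=|S^\perp\circ R|=2^{-1/2}|S-R|$. Since $D\pi$ is the projection $R$
followed by an isometry, the Jacobian $J\pi$ of $\pi$ on $S$ satisfies
$|1-J\pi-\sigma^2/2|\lesssim\sigma^4$. For an integer $Q$ put
\[
 \nu=\pi(\sigma^2\mu),\qquad e=\pi(\mu)-Q\LL^n,\qquad w=e-\nu/2 .
\]
Let $d(c,r)=\pi(\mu)(B_r(c))/\LL^n(B_r(c))$, and define $h_\pi(c,r)$ like $h$,
using the set $\pi^{-1}(B_r(c))$. If $X$ is a vector field on the target and
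$\eta(\xi)\in R(\xi)$ is its lift, then
\begin{equation}\label{lift}
 |\Div_\mu\eta-(\Div X)\circ\pi|\lesssim\sigma^2\,(|DX|+|X|/\rho)\circ\pi,
\end{equation}
where $1/\rho=0$ in the flat case.
\end{miniremark}

\begin{lemma}\label{lem:count}
Suppose $M<\infty$. Then there exists $\delta>0$ with the following property.

If $d(c,2r)\le M$, $\nu(B_{2r}(c))\le\delta r^n$ and $h_\pi(c,2r)\le\delta$, then
there is an integer $Q\ge0$, the \emph{count} of $B_r(c)$, such that
$|d(c',s)-Q|<1/4$ whenever $B_s(c')\subset B_{3r/2}(c)$ and $s\ge r/8$.
\end{lemma}
\begin{proof}
Consider a sequence with $r=1$ and $\delta\to0$, and translate the target so that
$c$ is fixed. By \eqref{lift}, a subsequence of $\pi(\mu_i)$ converges on $B_2(c)$
to $Q\LL^n$ with a constant $Q$. It suffices to show that $Q$ is an integer.

By the lower mass bound, a bounded number of unit balls cover
$\spt\mu_i\cap\pi^{-1}(B_1(c))$. Pass to a subsequence and group the balls whose
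distances stay bounded. After translation, each group has an integral limit
\cite[6.4]{Al}, and $\pi$ converges near it to a flat or polar projection with
Jacobian $1$ on that limit. The area formula gives the assertion.
\end{proof}

\begin{remark}\label{rem:chain}
Among balls satisfying these hypotheses the count is locally constant in $(c,r)$.
Moreover, suppose $B_r(c)$ has count $Q\le M-1$ and
$\nu(B_{2t}(c))\le\delta t^n$ for $s\le t\le r$. Induction over dyadic radii gives
$|d(c,t)-Q|<1/4$ for $s/4\le t\le r$.
\end{remark}

\begin{lemma}\label{lem:defect}
Suppose $M<\infty$. Then there exists $\delta>0$ with the following property.

If $d(c,4r)\le M$, $\nu(B_{4r}(c))\le\delta r^n$, $h_\pi(c,4r)\le\delta$, and $Q$
is the count of $B_r(c)$, then
\[
 |w|(B_r(c))\lesssim\pi(\sigma^4\mu)(B_{4r}(c)),\qquad
 |e|(B_r(c))\lesssim\nu(B_{4r}(c)).
\]
\end{lemma}
\begin{proof}
Take $\delta_1$ from Lemma \ref{lem:count} for $4^nM+2$, small, and let
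$\delta\le16^{-n}\delta_1$. Every $B_r(c')$ with $c'\in B_r(c)$ has count $Q$. Let
$Y$ be the set of $c'\in B_r(c)$ with $\nu(B_{2t}(c'))\le\delta_1t^n$ for all
$t\le r$.

If $c'\notin Y$, choose $t$ violating this inequality and larger than half the
supremum of such radii. By Remark \ref{rem:chain}, $d(c',2t)\le Q+1$. The Cauchy
Schwarz inequality then gives
\[
 |w|(B_{2t}(c'))\lesssim t^n\lesssim\pi(\sigma^4\mu)(B_{2t}(c')).
\]
Besicovitch's covering theorem yields the estimate off $Y$.

At points of $Y$ one has $|d(c',t)-Q|<1/4$ for all $t\le r$, so
$\pi(\mu)\llcorner Y\ll\LL^n$. By the area formula, the densities of $\pi(\mu)$
and $\nu$ at almost every point of $Y$ are the sums of $\theta^n/J\pi$ and of
$\sigma^2\theta^n/J\pi$ over the fibre. Hence $\sigma^2\lesssim\delta_1$ on the
fibre, and the sum of $\theta^n$ is $Q$. Thus
\begin{equation}\label{onY}
 w\llcorner Y=\pi\big((1-J\pi-\sigma^2/2)\mu\big)\llcorner Y,\qquad
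 |w|\llcorner Y\lesssim\pi(\sigma^4\mu)\llcorner Y\lesssim\delta_1\nu\llcorner Y .
\end{equation}
\end{proof}

\begin{lemma}\label{lem:integer}
Suppose $\mu(B_{4r}(a))\le Mr^n$ and $h(a,4r)\le1$. Then
\[
 \dist(2\Theta(a,r),\mathbb Z)\lesssim E(a,4r)+h(a,4r)^2 .
\]
\end{lemma}
\begin{proof}
One may assume that $a=0$, $r=1$, and that the right hand side is small. Use the
polar projection of a minimising $L$. Since
$|x|^2\sigma^2=|x^\perp|^2+|x|^2\tau_L^2$ and
$|x^\perp|\le|\xi^\perp|+|y|\tau_L$, the measure $\phi=\rho^2\nu\llcorner B_3$ has
mass $\lesssim E(0,4)$. The balls $B_{1/8}((1,y))$, $|y|\le1$, have a common count
$Q$. The main point is
\begin{equation}\label{weighted}
 \int_{\half\cap B_1}\rho^2\ud|e|\lesssim E(0,4).
\end{equation}
Let $c=(\rho,y)\in\half\cap B_1$, and take $\delta$ from Lemma \ref{lem:defect}.

Suppose first that $\nu(B_{s/2}((s,y)))>\delta(s/8)^n$ for some $s\in[\rho,1]$.
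Then $s^{n+2}\lesssim\phi(B_{2s}(c))$, so $s$ is small. The upper mass bound gives
$\int_{\half\cap B_{2s}(c)}\rho^2\ud|e|\lesssim s^{n+2}$. Such points are handled
by Besicovitch's theorem.

Otherwise $B_{\rho/8}(c)$ has count $Q$ by Remark \ref{rem:chain}, and Lemma
\ref{lem:defect} gives
$\int_{B_{\rho/8}(c)}\rho^2\ud|e|\lesssim\phi(B_{\rho/2}(c))$. These points can be
covered by a subfamily of the smaller balls for which the larger ones have bounded
overlap. This proves \eqref{weighted}.

Testing with $\psi(|\xi|^2)x$ yields
\[
 \int\psi\,(1+\tau_L^2)\ud\mu=\int-2\psi'|x|^2+2\psi'x^\perp\cdot\xi^\perp
 -\psi\,x^\perp\cdot H\ud\mu .
\]
As $\int_\half-2\psi'\rho^2\ud\LL^n=1/2$, estimate \eqref{weighted} shows
$|\Theta(0,1)-Q/2|\lesssim E(0,4)+h(0,4)^2$.
\end{proof}

\section{A one sided comparison of mass and tilt}\label{s:signed}
Only the flat case is considered in this section, and $Q\in\N$ is fixed. The
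measure $w$ may be comparable to $\nu$, as small catenoids show for $n\ge3$. It is
proved that in the limit its positive part is negligible.

\begin{definition}\label{def:flat}
A \emph{flat sequence} over an open set $\Omega\subset T$ consists of varifolds
$\mu_i$ in $\pi^{-1}(\Omega)$ and positive numbers $\lambda_i\to0$ such that
\[
 \pi(\mu_i)\to Q\LL^n,\qquad\sup_i\lambda_i^{-2}\nu_i(\Omega)<\infty,\qquad
 \|H_i\|_{L^p(\mu_i)}=o(\lambda_i).
\]
By Lemma \ref{lem:defect} one may pass to a subsequence along which $\nu_i$,
$e_i$, $w_i$ and $\pi(\sigma^4\mu_i)$, divided by $\lambda_i^2$, converge weakly.
The limits are called $\bar\nu$, $\bar e$, $\bar w$ and $\bar\nu_4$. Applying that
lemma on Whitney balls of open subsets gives
$|\bar w|\lesssim\bar\nu_4\lesssim\bar\nu$.
\end{definition}

\begin{theorem}\label{thm:signed}
Every flat sequence satisfies $\bar w\le0$.
\end{theorem}
\begin{proof}
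Let $\kappa\ge0$ be the least number such that $\bar w\le\kappa\bar\nu$ for all
flat sequences, and suppose $\kappa>0$.

\emph{Step 1. For $\varepsilon>0$ there are $\delta>0$ and $\Gamma_\varepsilon$
with the following property. If $d(c,4r)\le Q+1$, $|d(c,r)-Q|\le1/4$,
$\nu(B_{4r}(c))\le\delta r^n$, $h_\pi(c,4r)\le\delta$, and $\varphi$ vanishes off
$B_r(c)$ with $0\le\varphi\le1$, $\Lip\varphi\le1/r$, then}
\[
 \int\varphi\ud(w-\kappa\nu)\le\varepsilon\,\nu(B_{4r}(c))
 +\Gamma_\varepsilon r^nh_\pi(c,4r)^2 .
\]
Indeed, take counterexamples with $r=1$, $\delta=1/i$, $\Gamma_\varepsilon=i$, and
put $\lambda_i^2=\nu_i(B_4(c))$. The left hand side is $\lesssim\lambda_i^2$ by
Lemma \ref{lem:defect}, so $\|H_i\|_{L^p}=o(\lambda_i)$. By the proof of Lemma
\ref{lem:count} this is a flat sequence, and it contradicts the definition of
$\kappa$.

\emph{Step 2. There is a flat sequence over $B_8$ with
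$\nu_i(B_8)\le\lambda_i^2$, $\bar w=\kappa\bar\nu$ and $\bar\nu(\bar B_1)>0$.}
For each $k$ take a flat sequence with $\mathrm d\bar w/\mathrm d\bar\nu>\kappa-1/k$
on a set of positive measure. At $\bar\nu$ almost every $c$ there are arbitrarily
small $r$ with $\bar\nu(\bar B_{8r}(c))\le10^n\bar\nu(B_r(c))$, since otherwise
$\bar\nu(B_r(c))=o(r^n)$. Rescale such a ball about a Lebesgue point in that set,
normalise by the $\nu_i$ measure of $B_8$, and take a diagonal sequence.

This sequence is fixed from now on, and the index $i$ is mostly suppressed. Fix a
smooth radially nonincreasing $\chi$, equal to $1$ on $B_{1/2}$ and supported in
$B_1$. For a measure $\phi$ write $\phi[c,r]=r^{-n}\int\chi((y-c)/r)\ud\phi$.
Given $\varepsilon$, let $\delta'$ be a small multiple of
$\min\{\delta,\kappa\}$. Call $B_r(c)$ \emph{deficient} if $c\in B_2$,
$r\le1/10$, and
\[
 w[c,r]\le(\kappa/2)\,\nu[c,r],\qquad
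 \nu(B_t(c))\le\delta't^n\quad\text{for }r\le t\le1 .
\]

\emph{Step 3. Uniformly over finite disjointed families of deficient balls,}
\[
 \sum_kr_k^n\,\nu[c_k,r_k]\lesssim\varepsilon\lambda_i^2+o(\lambda_i^2).
\]
Let $\ell(y)$ be the minimum of $1/10$ and the numbers $r_k+|y-c_k|$. As
$\Lip\ell\le1$, the ball $\bar B_4$ is covered by balls $B_{s_l}(y_l)$ with
$y_l\in\bar B_4$, $s_l=\ell(y_l)/10$, whose fourfold enlargements have bounded
overlap, and there is a subordinate partition of unity with
$\Lip\varphi_l\lesssim1/s_l$. For large $i$ one has
$\nu(B_{4t}(y_l))\lesssim\delta't^n$ whenever $s_l\le t\le1$. By Remark
\ref{rem:chain}, Step 1 applies to these balls.

Fix a smooth $0\le\varphi_0\le1$, equal to $1$ on $B_3$ and supported in $B_4$,
and put $\varphi=\varphi_0-\sum_k\chi((y-c_k)/r_k)$. Then $\varphi\ge0$. If
$B_{s_l}(y_l)$ meets $B_{r_k}(c_k)$ then $s_l\lesssim r_k$, so
$\Lip(\varphi\varphi_l)\lesssim1/s_l$. H\"older's inequality gives
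$\sum_ls_l^nh_\pi(y_l,4s_l)^2\lesssim\|H\|_{L^p}^2$. Hence
$\int\varphi\ud(w-\kappa\nu)\lesssim\varepsilon\lambda_i^2+o(\lambda_i^2)$. On the
other hand, by Step 2,
\[
 o(\lambda_i^2)=\int\varphi_0\ud(w-\kappa\nu)\le\int\varphi\ud(w-\kappa\nu)
 -\frac\kappa2\sum_kr_k^n\,\nu[c_k,r_k].
\]

\emph{Step 4. There holds $\int_{\pi^{-1}(B_2)}\sigma\ud\mu_i=o(\lambda_i)$.}
Let $Y$ be the set of $c\in B_2$ with $\nu(B_t(c))\le\delta't^n$ for all $t\le1$.
By \eqref{onY} and differentiation with respect to $\LL^n$, at $\nu$ almost every
$c\in Y$ all small balls are deficient and satisfy
$\nu(B_r(c))\lesssim r^n\nu[c,r]$. Vitali's theorem and Step 3 give
$\nu(Y)\lesssim\varepsilon\lambda_i^2+o(\lambda_i^2)$. The stopping argument in
Lemma \ref{lem:defect} gives
$\pi(\mu)(B_2\setminus Y)\lesssim\lambda_i^2/\delta'$. Apply the Cauchy Schwarz
inequality on both sets, let $i\to\infty$, and then $\varepsilon\to0$.

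\emph{Step 5.} Fix $1<\gamma<\gamma'<2$ with $1/\gamma-1/2\le\kappa/4$, and put
$\varrho_i=\lambda_i^{2/\gamma'}$. Then $\varrho_i=o(\lambda_i)$ and
$\lambda_i^2\varrho_i^{-\gamma}\to0$. For a large constant $A$ let
\[
 F=\{c\in B_2:\nu[c,r]\ge A\lambda_i^2r^{-\gamma}\text{ for some }
 r\in[\varrho_i,1]\}.
\]
\emph{Then $\nu(F)=o(\lambda_i^2)$.}
For $c\in F$ take the largest such $r$. Then $r\le1/10$ if $A$ is large, and
$\nu[c,t]\le A\lambda_i^2t^{-\gamma}$ for $r\le t\le1$, with equality at $r$.
These numbers tend to zero uniformly, so $d(c,t)\le Q+1$ for those $t$.

Let $\mathbf a=TS^\perp T$, a positive semidefinite form on $T$ with trace
$\sigma^2$. A field $X(y)\in T$ satisfies
$\Div_\mu X=\Div X-\mathbf a\cdot DX$ and $|X\cdot H|\le\sigma|X||H|$. For
$X=\chi((y-c)/t)(y-c)$ the part of $\mathbf a\cdot DX$ containing $D\chi$ is
nonpositive. Therefore
\[
 t\partial_t\,e[c,t]\ge-\nu[c,t]-o(\lambda_i)\,\nu[c,t]^{1/2}.
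\]
Integrating, and using $e[c,1]\lesssim\lambda_i^2$, one obtains
$e[c,r]\le(1/\gamma+O(1/A)+o(1))\,\nu[c,r]$. Thus $B_r(c)$ is deficient when $A$
and $i$ are large. Also $\nu(B_{5r}(c))\lesssim r^n\nu[c,r]$. The $5r$ covering
lemma and Step 3 give the assertion, since $\varepsilon$ is arbitrary.

\emph{Step 6.} Let $\xi_0=c+z_0\in\spt\mu$ with $c\in B_2\setminus F$. For a large
constant $A'$ take a smooth $f:T^\perp\to[0,1]$, equal to $1$ on
$B_{A'\lambda_i}(z_0)$ and supported in $B_{2A'\lambda_i}(z_0)$, with
$|Df|\le2/(A'\lambda_i)$. Put $\phi=\pi(f(z)\mu)$. Testing with $f(z)X(y)$, where
$X$ is as in Step 5, gives for $\varrho_i\le t\le1$
\begin{align*}
 |t\partial_t\phi[c,t]|&\lesssim t^{-n}\int_{\pi^{-1}(B_t(c))}\sigma^2
 +\frac{t\sigma}{A'\lambda_i}+t|H|\ud\mu\\
 &\lesssim A\lambda_i^2t^{-\gamma}+\frac{A^{1/2}}{A'}\,t^{1-\gamma/2}
 +o(1)\,t^{1-n/p}.
\end{align*}
The lower mass bound on $B_{\varrho_i/2}(\xi_0)$ gives $\phi[c,\varrho_i]\ge c_1>0$.
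Fixing $A'$ large, one infers $\phi[c,1]\ge c_1/2$ for large $i$.

Consequently the set $Z$ of all such heights $z_0$ contains only a bounded number
of points with mutual distances at least $4A'\lambda_i$. After merging, $Z$ is
covered by balls of a common radius $\lesssim\lambda_i$ whose doubles are
disjoint. Hence there is a smooth $\zeta:T^\perp\to T^\perp$ with
$|\zeta|\lesssim\lambda_i$, $|D\zeta|\lesssim1$, and $D\zeta$ equal to the
identity on $Z$.

Test with $\varphi(y)\zeta(z)$, where $\varphi\ge0$ is supported in $B_2$ and
equals $1$ on $\bar B_1$. The divergence of $\zeta(z)$ along $S$ is $\sigma^2$ if
$z\in Z$, and is $O(\sigma^2)$ everywhere. By Steps 4 and 5,
\[
 \int\varphi\ud\nu\lesssim\nu(F)+\lambda_i\int_{\pi^{-1}(B_2)}\sigma+|H|\ud\mu
 =o(\lambda_i^2).
\]
This contradicts $\bar\nu(\bar B_1)>0$.
\end{proof}

\section{Decay with a small exponent}\label{s:power}
The purpose of this section is to prove power decay of $E$ at most points of
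$\Sigma(\mu)$. It is essential for Section \ref{s:blow} that the bound is linear in
the excess at the initial scale.

\begin{miniremark}\label{nonflat}
By compactness, $b\in\spt\mu$ belongs to $\Sigma(\mu)$ if and only if there are
$c_0,r_0>0$ such that
\begin{equation}\label{np}
 r^{-n}\int_{B_r(b)}|S^\perp\circ T|^2\ud\mu\ge c_0
 \quad\text{for }r\le r_0,\ T\in G(n+m,n).
\end{equation}
In particular, $\Sigma(\mu)$ is a Borel set. Regard $c_0$ as fixed. Taking
$T\supset L\cup\{v\}$, and then $v\in L'$, one obtains for all $v,L,L'$
\begin{equation}\label{coercive}
\begin{aligned}
 |L^\perp v|^2&\lesssim r^{-n}\int_{B_r(b)}|v^\perp|^2+|v|^2\tau_L^2\ud\mu,\\
 |L-L'|^2&\lesssim r^{-n}\int_{B_r(b)}\tau_L^2+\tau_{L'}^2\ud\mu .
\end{aligned}
\end{equation}
If $b_1,\dots,b_n\in\bar B_r(b)$ span a simplex of $n-1$ dimensional measure
$\gtrsim r^{n-1}$, then
\begin{equation}\label{span}
 E(b,r)\lesssim D(b,r)+\sum_kD(b_k,r).
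\end{equation}
To see this, let $L$ be spanned by the vectors $b_k-b_1=(\xi-b_1)-(\xi-b_k)$ and
use \eqref{drop}.
\end{miniremark}

\begin{lemma}\label{lem:rect}
Every Borel subset of $\Sigma(\mu)$ of positive $\HH^{n-1}$ measure contains a
compact set $K$ with $0<\HH^{n-1}(K)<\infty$ and the following properties. It lies
in an $n-1$ dimensional submanifold of class $\mathcal C^1$. On $K$, \eqref{np}
holds uniformly and $W(\cdot,r)\to0$ uniformly. For $b\in K$ and uniformly small
$r$,
\begin{equation}\label{loj}
 W(b,r)\lesssim E(b,4r)+h(b,4r)^2 .
\end{equation}
\end{lemma}
\begin{proof}
There is a compact subset $K$ of finite positive measure \cite[2.10.47--48]{Fe}.
Shrinking it, one arranges the two uniformity properties, and
$\phi(B_r(b))\lesssim r^{n-1}$ for $b\in K$ and small $r$, where
$\phi=\HH^{n-1}\llcorner K$.

Let $a\in K$, and let $\bar b$ be the centroid of $\phi\llcorner B_r(a)$. Let
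$\kappa_1\ge\kappa_2\ge\dots$ be the eigenvalues of
$\int_{B_r(a)}(b-\bar b)\otimes(b-\bar b)\ud\phi$, and let $T$ be spanned by the
first $n$ eigenvectors. For any $\xi$ and $S$,
\[
 \kappa_n|S^\perp\circ T|^2\le\int_{B_r(a)}|S^\perp(b-\bar b)|^2\ud\phi(b)
 \le\int_{B_r(a)}|S^\perp(b-\xi)|^2\ud\phi(b).
\]
Integrating over $\xi\in B_r(a)$ and using \eqref{np} and \eqref{drop} gives
\[
 \beta(a,r)^2:=\inf_Pr^{-n-1}\int_{B_r(a)}\dist(b,P)^2\ud\phi
 \lesssim r^{1-n}\int_{B_r(a)}D(b,r)\ud\phi(b),
\]
where $P$ ranges over affine $n-1$ planes. By Fubini's theorem,
$\int_0\beta(a,r)^2\ud r/r<\infty$ for $\phi$ almost all $a$. A finite measure with
this property and with positive finite upper $n-1$ density almost everywhere is
$n-1$ rectifiable, by Azzam and Tolsa \cite[Theorem 1.1]{AT}. So one may assume
that $K$ lies in a submanifold of class $\mathcal C^1$.

At a density point $a$ of $K$ in that submanifold, \eqref{span} gives
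$E(a,r)\to0$. Hence $2\theta^n(\mu,a)\in\N$ by Lemma \ref{lem:integer}. Shrink $K$
so that this holds on all of $K$. For small $r$ one then has
$|\Theta(b,r)-\theta^n(\mu,b)|<1/4$ on $K$, and \eqref{loj} follows from Lemma
\ref{lem:integer}.
\end{proof}

In the next two lemmas such a set $K$ is fixed and $r$ is small.

\begin{lemma}\label{lem:simon}
Suppose $a,b\in K$, $|b-a|\le r$ and $L\in G(n+m,n-1)$. Then
\[
 W(b,r)+r^{-2}|L^\perp(b-a)|^2\lesssim E(a,5r,L)+h(a,5r)^2 .
\]
\end{lemma}
\begin{proof}
Assume $r=1$, denote the right hand side by $N$, and let $v=L^\perp(b-a)$. Since
$|(b-a)^\perp|\le|v|+\tau_L$, inequality \eqref{loj} gives
$W(b,1)\lesssim N+|v|^2$. For $t\le1/4$, \eqref{coercive} and \eqref{drop} give
\[
 |v|^2\lesssim t^{-n}\int_{B_t(b)}|(\xi-b)^\perp|^2+|(\xi-a)^\perp|^2+\tau_L^2\ud\mu
 \lesssim t^2W(b,1)+t^{-n}N .
\]
Choose $t$ small and absorb.
\end{proof}

\begin{lemma}\label{lem:hole}
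There exists $\beta>0$ with the following property. Let $a$ be a density point of
$K$, and let $G(y)=a+y+o(|y|)$ parametrise the submanifold containing $K$ as a
graph over its tangent plane $L$ at $a$. Put $\Lambda=160n$,
$N=E(a,\Lambda r)+h(a,\Lambda r)^2$ and $P=[-r,r]^{n-1}\subset L$.

Then there are Borel $A\subset P\cap G^{-1}(K)$ and $M:A\to[1,\infty)$ such that
$\LL^{n-1}(P\setminus A)=o(r^{n-1})$, $\int_AM\ud\LL^{n-1}\lesssim r^{n-1}$, and
\[
 E(G(y),s)+h(G(y),s)^2\le M(y)\,(s/r)^{2\beta}N
 \quad\text{for }y\in A,\ 0<s\le4nr .
\]
\end{lemma}
\begin{proof}
Call a dyadic subcube of $P$ good if at least half of its measure lies in
$G^{-1}(K)$. Let $A_k$ be the set of $y\in P\cap G^{-1}(K)$ whose cubes of
generation at most $k$ are all good. For $k\le0$ this is $P\cap G^{-1}(K)$. Put
$A=\bigcap_kA_k$. Considering maximal bad cubes, one sees that
$\LL^{n-1}(P\setminus A)\le3\LL^{n-1}(P\setminus G^{-1}(K))=o(r^{n-1})$.

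Let $r_k=2^{-k}4nr$, and let $P'$ be a cube of generation $k\ge0$ meeting $A_k$.
Then $P'\cap G^{-1}(K)\subset A_k$. On at least a quarter of $P'$, contained in
this set, $D(G,r_k)$ is at most twice its average over the set. This portion
contains the vertices of a simplex of measure $\gtrsim r_k^{n-1}$. So
\eqref{span}, summed over $P'$, yields
\begin{equation}\label{averaged}
 \int_{A_k}E(G,r_k)\lesssim\int_{A_k}D(G,r_k)
 \le\int_{A_k}W(G,r_{k-3})-W(G,r_{k+2}).
\end{equation}
Let $I_k=\int_{A_k}W(G,r_k)$, a nonincreasing sequence. Bound $W(G,r_{k+2})$ by
\eqref{loj}, apply \eqref{averaged}, and move the last term of \eqref{averaged} to
the left. Since $A_{k+2}\subset A_k\subset A_{k-3}$, this gives constants
$\vartheta<1$ and $\Gamma$ with
\[
 I_{k+2}\le\vartheta I_{k-3}+\Gamma\,2^{-2k(1-n/p)}r^{n-1}N
 \quad\text{for }k\ge0 .
\]
By Lemma \ref{lem:simon}, $I_{-3}\lesssim r^{n-1}N$. Hence $I_k$, and by
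\eqref{averaged} also $\int_AE(G,r_k)$, is $\lesssim2^{-4\beta k}r^{n-1}N$ for some
$0<\beta<1-n/p$. Take for $M$ a large multiple of
$1+N^{-1}\sum_{k\ge0}2^{2\beta k}E(G,r_k)$, omitting the sum if $N=0$, and discard
the null set where it is infinite.
\end{proof}

\begin{lemma}\label{lem:cone}
Suppose $\beta>0$ is fixed, $b$ satisfies \eqref{np}, $r\le r_0$, and
$E(b,s)+h(b,s)^2\le\gamma^2(s/r)^{2\beta}$ for $0<s\le r$.

Then $\mu$ has a unique tangent cone $C_b$ at $b$. It is an open book, with spine
$L_b$ say, and for $s\le r$ and $f$ supported in $B_1$,
\begin{gather*}
 E(b,s,L_b)+\int_{B_{1/2}}\dist(\cdot,\spt C_b)^2\ud\mu_{b,s}
 \lesssim\gamma^2(s/r)^{2\beta},\\
 \Big|\int f\ud\mu_{b,s}-\int f\ud C_b\Big|\lesssim\gamma(s/r)^\beta\Lip f .
\end{gather*}
\end{lemma}
\begin{proof}
Let $H_s$ be the mean curvature of $\mu_{b,s}$. Testing with $f(\xi)\xi$ gives, for
smooth $f$,
\begin{equation}\label{radial}
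 s\partial_s\int f\ud\mu_{b,s}=\int-Df\cdot\xi^\perp+f\,\xi\cdot H_s\ud\mu_{b,s}.
\end{equation}
Integration in $s$ proves uniqueness and the second estimate. By
\eqref{coercive}, the minimising planes at dyadic scales converge geometrically to
a plane $L_b$, and $E(b,s,L_b)$ obeys the stated bound. The tangent planes of
$C_b$ contain $L_b$. So $C_b$ is the product of $L_b$ and a one dimensional
stationary integral cone, and it is not a plane.

Let $q=\dist(\cdot,\spt C_b)^2$ and $Z(s)=\int q\,\psi(|\xi|^2)\ud\mu_{b,s}$. The
inequality $|Dq|\le2q^{1/2}$ is preserved under mollification, and
$\xi\cdot\xi^\perp=|\xi^\perp|^2$. Thus \eqref{radial} gives
$|sZ'|\lesssim Z^{1/2}\gamma(s/r)^\beta+\gamma^2(s/r)^{2\beta}$. Since $Z(0+)=0$,
integration yields $\sup_{t\le s}Z(t)\lesssim\gamma^2(s/r)^{2\beta}$.
\end{proof}

\begin{remark}\label{rem:K}
By Lemmas \ref{lem:hole} and \ref{lem:cone}, almost every $b\in K$ has a unique
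tangent cone, which is an open book. Using Lusin's theorem, one may therefore add
the following to the conclusion of Lemma \ref{lem:rect}: $C_b$ exists for all
$b\in K$, its data $J$ and $Q_j$ are constant on $K$, and $L_b$ and $\omega_j(b)$
are continuous on $K$. At a density point $a$, Lemma \ref{lem:simon} shows that
$L_a$ is the tangent plane of the submanifold containing $K$.
\end{remark}

\section{The blow-up}\label{s:blow}
Here it is shown that the linearised pages are single valued and harmonic up to
the spine. Lemma \ref{lem:ucp} uses a monotonicity formula of Weiss type, compare
the frequency arguments in \cite{O1,O2}.

\begin{lemma}\label{lem:ucp}
Suppose $g$, $\mathbf e$, $\mathbf f$, $\mathbf t$ are two real, one vector, and
one symmetric matrix valued Radon measure on a ball $B_{r_1}\subset\R^n$, and
\begin{equation}\label{system}
\begin{gathered}
 Dg=2\mathbf f,\qquad\Div\mathbf f=\tr\mathbf t,\qquad D\mathbf e=\Div\mathbf t,
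 \qquad\mathbf e\le\tfrac12\tr\mathbf t,\\
 s^2g+2s\,v\cdot\mathbf f+\mathbf t(v,v)\ge0\quad\text{for }s\in\R,\ v\in\R^n.
\end{gathered}
\end{equation}
If all four measures vanish near the centre, then $g=0$.
\end{lemma}
\begin{proof}
With $\varphi=(r^2-|y|^2)_+$ let
\[
 Z=\int\varphi^2\ud g,\quad I=\int\varphi^3\ud\tr\mathbf t,\quad
 A=2\int\varphi^3\ud\mathbf e,\quad B=\int\varphi^2\ud\mathbf t(y,y).
\]
The three equations give
\[
 I=6\int\varphi^2\,y\cdot\mathrm d\mathbf f,\qquad rZ'=(n+4)Z+I/3,\qquad
 rA'=(n+6)A-2I+12B .
\]
For $\kappa\ge1$, the function $\Phi=r^{-n-4-2\kappa}(A-6\kappa Z)$ therefore
satisfies
\[
 r^{n+5+2\kappa}\Phi'=(2\kappa-2)(I-A)+12\,(B-\kappa I/3+\kappa^2Z).
\]
Both terms are nonnegative by the two inequalities in \eqref{system}. As $\Phi=0$
for small $r$, it follows that $A\ge6\kappa Z$ for every $\kappa\ge1$. Thus $Z=0$.
\end{proof}

\begin{lemma}\label{lem:limit}
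Suppose $\mu_i,\lambda_i$ is a flat sequence over $\Omega$, $|z|\to0$ uniformly on
$\spt\mu_i$, and $\lambda_i^{-2}\int|z|^2\ud\mu_i$ is bounded.

Then there are a harmonic $u:\Omega\to T^\perp$ and measures satisfying
\eqref{system} and $|\mathbf e|\lesssim\tr\mathbf t$ such that, along a
subsequence,
\begin{align*}
 \lambda_i^{-2}\pi\big(|z-\lambda_iv(y)|^2\mu_i\big)&\to g+Q|u-v|^2\LL^n
 \quad\text{for smooth }v:\Omega\to T^\perp,\\
 \lambda_i^{-2}\pi\big(|S-S_i|^2\mu_i\big)&\to2\tr\mathbf t ,
\end{align*}
where $S_i$ is the tangent plane of the graph of $\lambda_iu$ over $y$.
\end{lemma}
\begin{proof}
Let $\mathbf a=TS^\perp T$ and $\mathbf b=T^\perp ST$, so that
$\mathbf b^*\mathbf b=\mathbf a-\mathbf a^2\le\mathbf a$. Pass to weak limits
\begin{gather*}
 \lambda_i^{-1}\pi(z\mu_i)\to Qu,\qquad\lambda_i^{-2}\pi(|z|^2\mu_i)\to\bar g,\\
 \lambda_i^{-2}\pi(\mathbf b^*z\,\mu_i)\to\bar{\mathbf f},\qquad
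 \lambda_i^{-2}\pi(\mathbf a\,\mu_i)\to\bar{\mathbf t},
\end{gather*}
the last of which has trace $\bar\nu$. Let $X(y)\in T$ and $\varphi(y)\in\R$ have
compact support, and let $k\in T^\perp$. Testing with $(z\cdot k)X$ shows
$\lambda_i^{-1}\pi(\mathbf b\mu_i)\to Q\,Du$. Testing with $\varphi k$ then shows
$\Delta u=0$. The fields $|z|^2X/2$, $\varphi z$ and $X$ give, in turn,
\[
 D\bar g=2\bar{\mathbf f},\qquad\Div\bar{\mathbf f}=\bar\nu,\qquad
 D\bar e=\Div\bar{\mathbf t}.
\]
Here terms containing $|z|^2\sigma^2$ disappear because $|z|\to0$ uniformly, and
the curvature terms disappear because $\|H_i\|_{L^p}=o(\lambda_i)$ and
$|X\cdot H_i|\le\sigma|X||H_i|$.

The functions $Q|u|^2$, $Q\,Du^*u$, $Q\,Du^*Du$ and $Q|Du|^2/2$ satisfy the same
three equations. Subtract them from $\bar g,\bar{\mathbf f},\bar{\mathbf t},\bar e$
to define $g,\mathbf f,\mathbf t,\mathbf e$. Then
$\mathbf e-\frac12\tr\mathbf t=\bar w\le0$ by Theorem \ref{thm:signed}. The last
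inequality of \eqref{system} follows by expanding
$|s(z-\lambda_iu)+(\mathbf b-\lambda_iDu)v|^2\ge0$. The two limits in the statement
also follow by expansion, using locally uniformly
\[
 |S-S_i|^2=2\sigma^2-4\lambda_i\,\mathbf b\cdot Du+2\lambda_i^2|Du|^2
 +O(\lambda_i^2\sigma+\lambda_i^3).
\]
Finally $\sigma^4\lesssim|S-S_i|^2+O(\lambda_i^2\sigma^2)$, so
$|\bar w|\lesssim\bar\nu_4\lesssim\tr\mathbf t$.
\end{proof}

\begin{lemma}\label{lem:step}
Fix $K$ as in Remark \ref{rem:K} and a density point $a$ of $K$. Suppose $r_i$ and
$\lambda_i$ are positive null sequences with $E(a,\Lambda r_i)\le\lambda_i^2$ and
$h(a,\Lambda r_i)=o(\lambda_i)$.

Then, for $0<\theta\le1/4$,
\[
 \limsup_{i\to\infty}\lambda_i^{-2}E(a,\theta r_i)\lesssim\theta^2,
\]
with a constant independent of $\theta$ and of the sequences.
\end{lemma}
\begin{proof}
It suffices to prove this along a subsequence. Work in the coordinates of
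$\mu_i=\mu_{a,r_i}$. These varifolds converge to $C_a$, whose data are denoted by
$L,Q_j,\omega_j$. Let $T_j=L\oplus\R\omega_j$, and let $G_i,A_i,M_i$ be the
rescaled objects of Lemma \ref{lem:hole}.

\emph{Step 1: the pages.} Let $b=G_i(y)$ with $y\in A_i$, and $M=M_i(y)$. Lemma
\ref{lem:cone} gives, for $s\le2n$,
\begin{equation}\label{atb}
 E(b,s,L_b)+s^{-n-2}\int_{B_s(b)}\dist(\xi-b,\spt C_b)^2\ud\mu_i
 \lesssim Ms^{2\beta}\lambda_i^2 .
\end{equation}
If $L_i$ minimises $E(0,\Lambda,\cdot)$, then \eqref{coercive} and Lemma
\ref{lem:simon} give
\begin{equation}\label{spines}
 |L_b-L_i|^2+|L_i^\perp b|^2\lesssim M\lambda_i^2 .
\end{equation}
Choose one such point $b_i$ with $M\lesssim1$, and let $C_i=C_{b_i}$. Replace
$L_i$ by the spine of $C_i$, which preserves \eqref{spines}. Then
\[
 \int_{B_2}\dist(\xi,\spt C_i)^2\ud\mu_i\lesssim\lambda_i^2 .
\]
By the continuity on $K$, the data of all these books converge to those of $C_a$.
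Identify the $j$-th page of $C_i$ with that of $C_a$, and with $\half$, by
rotations tending to the identity.

Over an open set with compact closure in $\half\cap B_2$, the part of $\mu_i$ near
the $j$-th page is, for large $i$, separated from the rest. Its height $z$ over
that page equals $\dist(\xi,\spt C_i)$ in modulus. Testing with $\varphi^2z$ bounds
its tilt by a multiple of $\lambda_i^2$. So it forms a flat sequence with $Q=Q_j$.
Lemma \ref{lem:limit} provides harmonic functions
$u_j:\half\cap B_2\to T_j^\perp$ with $\|u_j\|_{L^2}\lesssim1$, and measures
$g_j,\mathbf f_j,\mathbf t_j,\mathbf e_j$.

\emph{Step 2: boundary layers.} Fix a small dyadic number $s$. For each dyadic
cube $P\subset[-1,1]^{n-1}$ of side $s$ meeting $B_1$, and large $i$, choose
$y\in A_i\cap P$ with $M_i(y)\le2s^{1-n}\int_{A_i\cap P}M_i$. Put $b=G_i(y)$. Along
a subsequence $M_i(y)\to M_P$, and
\begin{equation}\label{sum}
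 \sum_Ps^{n-1}M_P\lesssim1 .
\end{equation}
The plane of the $j$-th page of $b+C_b$ is the graph of $\lambda_i\ell_{ij}$ over
the plane of the $j$-th page of $C_i$, with $\ell_{ij}$ affine. Comparing
\eqref{atb} at radius $2n$ with the height bound of Step 1, on a fixed ball inside
the page, bounds the coefficients of $\ell_{ij}$ by a multiple of $M_i(y)^{1/2}$.
So one may assume $\ell_{ij}\to\ell_j$. By \eqref{spines}, the spine $b+L_b$ is the
graph of $\lambda_iq_i$ over $L_i$, and one may assume that the affine maps $q_i$
converge to some $q:L\to L^\perp$.

The spine lies in every page, so
\[
 \ell_j(0,y)=T_j^\perp q(y).
\]
The $L_i^\perp$ component of $\omega_j(b)$ is
$\omega_j(b_i)+\lambda_i\partial_\rho\ell_{ij}+O(\lambda_i^2)$. Both books are
balanced, so
\[
 \sum_jQ_j\,\partial_\rho\ell_j=0 .
\]
Equip $\bigoplus_jT_j^\perp$ with the inner product weighted by the $Q_j$, and let
$\mathcal V$ be the subspace $\{(T_j^\perp v)_j:v\in L^\perp\}$. The two relations
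say that $\ell=(\ell_j)$ satisfies $\ell(0,y)\in\mathcal V$ and
$\partial_\rho\ell\in\mathcal V^\perp$.

On $O_P=(s/2,4s)\times3P$, estimate \eqref{atb} at a radius comparable to $s$ and
Lemma \ref{lem:limit} give
\begin{equation}\label{layer}
 g_j(O_P)+\int_{O_P}|u_j-\ell_j|^2\ud\LL^n\lesssim M_Ps^{n+2+2\beta}.
\end{equation}

\emph{Step 3: the sheets collapse.} Let $O_s=B_1\cap\{s\le\rho\le2s\}$. From
\eqref{sum}, \eqref{layer}, $\Delta g_j=2\tr\mathbf t_j$ and the positivity in
\eqref{system}, one obtains
\[
 g_j(O_s)\lesssim s^{3+2\beta},\qquad|\mathbf f_j|(O_s)\lesssim s^{2+2\beta},\qquad
 (|\mathbf t_j|+|\mathbf e_j|)(O_s)\lesssim s^{1+2\beta}.
\]
Extend these measures by zero to $B_1$. Cutting off test functions across $O_s$
causes errors $O(s^{2\beta})$, so the extensions satisfy \eqref{system}. Apply
Lemma \ref{lem:ucp} to balls in $B_1$ centred near $0$ in $\{\rho<0\}$. It follows
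that $g_j=0$, and hence $\mathbf t_j=0$, on $B_1$.

\emph{Step 4: reflection.} Write $u=(u_j)=u'+u''$ with values in $\mathcal V$ and
$\mathcal V^\perp$. By Step 2 and interior estimates for $u-\ell$,
\[
 \int_{O_s}|u''|^2\lesssim s^3,\qquad
 \int_{O_s}|\partial_\rho u'|^2\lesssim s^{1+2\beta}.
\]
Both are $o(s)$, so the odd extensions of $u''$ and $\partial_\rho u'$ are
harmonic. Then $u'$ is smooth up to the boundary and its even extension is
harmonic. Thus $|Du|+|D^2u|\lesssim1$ on $\half\cap B_{1/2}$. The map
$v\mapsto(T_j^\perp v)_j$ is injective on $L^\perp$ because $J\ge3$. Hence
$u_j(0,y)=T_j^\perp\Phi(y)$ for a smooth $\Phi$ with values in $L^\perp$.

\emph{Step 5: conclusion.} Let $L_i'$ be the graph of $\lambda_iD\Phi(0)$ over
$L_i$. Since $g_j$ and $\mathbf t_j$ vanish, Lemma \ref{lem:limit} shows that, on
the $j$-th page and weakly in $\half\cap B_1$,
\begin{align*}
 \lambda_i^{-2}\pi(|\xi^\perp|^2\mu_i)&\to Q_j|u_j(c)-Du_j(c)c|^2\LL^n,\\
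 \lambda_i^{-2}\pi(\tau_{L_i'}^2\mu_i)&\to Q_j|D_yu_j(c)-D_yu_j(0)|^2\LL^n .
\end{align*}
By \eqref{drop} and \eqref{loj} at $a$, one has
$\int_{B_t}|\xi^\perp|^2\ud\mu_i\lesssim t^{n+2}\lambda_i^2$ for all $t\le1/4$. This
forces $u_j(0)=0$. The two limit densities are therefore $\lesssim|c|^4$ and
$\lesssim|c|^2$ on $B_{1/2}$.

It remains to consider the tube $B_{1/2}\cap\{\dist(\cdot,L_i)<s\}$. It is covered
by balls of radius comparable to $s$ about the points $b$ of Step 2. On each of
them,
\[
 |\xi^\perp|+\tau_{L_i'}\lesssim|(\xi-b)^\perp|+\tau_{L_b}+|L_b^\perp b|+|L_b-L_i'| .
\]
By \eqref{atb}, \eqref{spines} and \eqref{sum}, the integral of
$|\xi^\perp|^2+\tau_{L_i'}^2$ over the tube is $\lesssim s\lambda_i^2$ for large
$i$. Therefore
$\limsup_i\lambda_i^{-2}E(0,\theta,L_i')\lesssim\theta^2+s\,\theta^{-n-2}$. Let
$s\downarrow0$.
\end{proof}

\section{Higher order rectifiability of the top stratum}\label{s:main}
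In this section the two main theorems are proved, and the exponent in the first is
shown to be optimal.

\begin{theorem}\label{thm:A}
Suppose $n<p<\infty$, $\alpha=1-1/p$, and $\mu$ satisfies $(H_p)$. Then the
following two statements hold:
\begin{enumerate}
\item At $\HH^{n-1}$ almost every $a\in\Sigma(\mu)$ there is a unique tangent
cone $C_a$. It is an open book, with spine $L_a$ say, and as $r\downarrow0$
\[
 E(a,r,L_a)+r^{-n-2}\int_{B_r(a)}\dist(\xi-a,\spt C_a)^2\ud\mu=o(r^{2\alpha}).
\]
\item $\Sigma(\mu)$ is $n-1$ rectifiable of class $\mathcal C^{1,\alpha}$.
\end{enumerate}
\end{theorem}
\begin{proof}[Proof of (1)]
By Lemma \ref{lem:cone} it suffices to prove $E(a,r)+h(a,r)^2=o(r^{2\alpha})$ almost
everywhere. If this failed on a set of positive measure, that Borel set would
contain a set $K$ as in Remark \ref{rem:K}. Since $\mu(K)=0$, the measure
$|H|^p\mu$ has $n-1$ density zero at $\HH^{n-1}$ almost all points of $K$
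\cite[2.10.19\,(4)]{Fe}. So there is a density point $a$ of $K$ with
$h(a,r)=o(r^\alpha)$.

Fix $\alpha<\alpha'<1$, and then $\theta$ so small that the bound in Lemma
\ref{lem:step} is less than $(\theta/\Lambda)^{2\alpha'}$. There is $\Gamma$ such
that, for all small $r$,
\[
 E(a,\theta r)\le(\theta/\Lambda)^{2\alpha'}E(a,\Lambda r)+\Gamma h(a,\Lambda r)^2 .
\]
Otherwise this fails with $\Gamma=i$ at radii $r_i\to0$. Then
$\lambda_i^2=E(a,\Lambda r_i)$ is positive, tends to zero, and satisfies
$h(a,\Lambda r_i)=o(\lambda_i)$, in contradiction to Lemma \ref{lem:step}. Iteration
gives $E(a,r)=o(r^{2\alpha})$, contrary to the choice of $K$.
\end{proof}
\begin{proof}[Proof of (2)]
For $l\in\N$ let $\Sigma_l$ be the set of $a\in\Sigma(\mu)$ with
$B_{2/l}(a)\subset U$, $\mu(B_{2/l}(a))\le l$ and $h(a,2/l)\le l$, which satisfy
\eqref{np} with $c_0=r_0=1/l$, and for which $E(a,r)+h(a,r)^2\le l\,r^{2\alpha}$
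whenever $r\le1/l$. These Borel sets cover $\HH^{n-1}$ almost all of $\Sigma(\mu)$.
Fix $l$, and let $a,b\in\Sigma_l$ with $r=|a-b|$ small. Lemma \ref{lem:cone} and
\eqref{coercive}, applied on $B_r(a)\subset B_{2r}(b)$ with
$v=(\xi-a)-(\xi-b)$, give
\begin{equation}\label{whitney}
 |L_a-L_b|\lesssim r^\alpha,\qquad|L_a^\perp(b-a)|\lesssim r^{1+\alpha}.
\end{equation}
Thus $\Sigma_l$ is locally the graph of a function on a subset of an $n-1$ plane
which satisfies Whitney's conditions of order $1+\alpha$. This function has an
extension of class $\mathcal C^{1,\alpha}$ \cite[VI.2.3]{St}.
\end{proof}

\begin{theorem}\label{thm:B}
Suppose $\mu$ satisfies $(H_\infty)$ with $H(\xi)=\mathbf h(\xi,T_\xi\mu)$, where
$\mathbf h:U\times G(n+m,n)\to\R^{n+m}$ is locally Lipschitzian.

Then $\Sigma(\mu)$ is $n-1$ rectifiable of class $\mathcal C^2$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{thm:A} with some $p>4n$. The sets $\Sigma_l$, now defined with
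$\alpha=3/4$, cover $\HH^{n-1}$ almost all of $\Sigma(\mu)$ and satisfy
\eqref{whitney}. Fix $l$ and $a\in\Sigma_l$. It will be shown that
\begin{equation}\label{second}
 |L_a^\perp(b-a)|\lesssim|b-a|^2\quad\text{for }b\in\Sigma_l\text{ near }a .
\end{equation}
This suffices by the lemma in the introduction of \cite{Me10}: a rectifiable $k$
varifold $\phi$ is rectifiable of class $\mathcal C^{1,1}$ on the set of points $a$
where $\int_{B_r(a)}\dist(\xi-a,T_a\phi)\ud\phi=O(r^{k+2})$. Apply it to
$\HH^{n-1}\llcorner\Sigma_l$, and recall that rectifiability of class
$\mathcal C^{1,1}$ implies that of class $\mathcal C^2$ \cite[3.1.15]{Fe}.

Assume $a=0$, and write $L=L_a$, $x=L^\perp\xi$. For $y\in L$ and small $s$ define
\[
 V(y,s)=s^{-n}\int x\,\psi(|\xi-y|^2/s^2)\ud\mu\in L^\perp .
\]
Let $\Psi(\xi)=-\frac12\int_{|\xi|^2}^\infty\psi$, so that $D\Psi=\psi(|\xi|^2)\xi$.
For $k\in L^\perp$, test with $(x\cdot k)\,\psi\,(\xi-y)$ and with
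$s^2\Psi((\xi-y)/s)\,k$. This gives $s\partial_sV=V_1+V_2$, where
\begin{align*}
 V_1&=-2s^{-n-2}\int x\,\psi'(|\xi-y|^2/s^2)\,|(\xi-y)^\perp|^2\ud\mu,\\
 V_2&=s^{2-n}\int\Phi((\xi-y)/s)\,H\ud\mu,\qquad
 \Phi(\xi)=\psi(|\xi|^2)\,x\otimes\xi-\Psi(\xi)L^\perp .
\end{align*}
Differentiating in $y\in L$, one obtains for $j\le2$
\begin{equation}\label{V}
 |D_y^jV_1|\lesssim s^{1-j}E(y,s,L),\qquad|D_y^jV_2|\lesssim s^{2-j}.
\end{equation}

\emph{Step 1. There holds $|V(y,r)|\lesssim r^2$ for $|y|\le r$.}
For $|y|\le s$ one has $E(y,s,L)\lesssim s^{2\alpha}$. Moreover
$|D_y^2V_2|\lesssim s^{\alpha/2}$ for such $y$. To see this, write
\[
 D_y^2V_2=\int(D_y^2\Phi)(\xi-y/s)\,\mathbf h(s\xi,S)\ud\mu_{0,s}
\]
and put $\varepsilon=s^{\alpha/2}$. Replace $\mathbf h(s\xi,S)$ by
$\mathbf h(0,L\oplus\R x)$ times a cutoff in $|x|$ which vanishes for
$|x|\le\varepsilon$ and equals $1$ for $|x|\ge2\varepsilon$. The tube has mass
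$\lesssim\varepsilon$, and outside it
$\sigma\lesssim(|\xi^\perp|+\tau_L)/\varepsilon$. So the error is
$\lesssim s+\varepsilon+s^\alpha/\varepsilon$. By Lemma \ref{lem:cone}, replacing
$\mu_{0,s}$ by $C_a$ then costs $\lesssim s^\alpha/\varepsilon$. The remaining
integral vanishes, since $C_a$ and the new factor are invariant along $L$.

Integrating from $r$ up to a fixed radius, and using $2\alpha>1$, gives
$|D_y^2V(y,r)|\lesssim1$ for $|y|\le r$. As $s\downarrow0$, both $V(0,s)$ and
$D_yV(0,s)$ tend to zero, the latter by the invariance of $C_a$ along $L$. So
\eqref{V} gives $|V(0,r)|\lesssim r^2$ and $|D_yV(0,r)|\lesssim r$. Step 1 follows
by Taylor's theorem.

\emph{Step 2.} Let $b=v+y\in\Sigma_l$ with $v\in L^\perp$, $y\in L$, and $r=|b|$
small. Put $\varrho=r^{3/2}$. By \eqref{whitney}, $|v|\lesssim r^{7/4}$, so
$|v|\le\varrho$ and $|v|^2/\varrho\lesssim r^2$. For $\varrho\le s\le r$, the decay
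at $b$ and \eqref{whitney} give $E(y,s,L)\lesssim r^{2\alpha}+|v|^2/s^2$. By
\eqref{V} and Step 1,
\[
 |V(y,\varrho)|\lesssim r^2+r^{1+2\alpha}+|v|^2/\varrho\lesssim r^2 .
\]
On the other hand, with $f(\xi)=x\,\psi(|\xi|^2)$,
\[
 V(y,\varrho)=\varrho\int f(\xi+v/\varrho)\ud\mu_{b,\varrho}.
\]
Replace $\mu_{b,\varrho}$ by $C_b$, using Lemma \ref{lem:cone}. Then replace $C_b$ by
its image $C'$ under a rotation which takes $L_b$ to $L$ and is within
$O(r^\alpha)$ of the identity. The total error is
$\lesssim\varrho\,r^\alpha\le r^2$.

Let $Q_j,\omega_j$ be the data of $C'$. Balancing gives $\int f\ud C'=0$. Since
$\int_\half\psi=\int_\half-2\rho^2\psi'=1/2$, Taylor's theorem gives
\[
 \varrho\int f(\xi+v/\varrho)\ud C'
 =\frac12\sum_jQ_j\big(v-(v\cdot\omega_j)\omega_j\big)+O(|v|^2/\varrho).
\]
Inequality \eqref{np} passes to $C'$. It shows that the inner product of the sum
with $v$ is $\gtrsim|v|^2$. Hence $|v|\lesssim r^2$, which is \eqref{second}.
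\end{proof}

\begin{remark}\label{rem:sharp}
The exponent $\alpha=1-1/p$ in Theorem \ref{thm:A} is optimal. Let
$\kappa_k=2^{k^2}$ and $a_k=k^{-2}\kappa_k^{-1-\alpha}$. Take $\chi\in C_c^\infty(\R)$
with $\chi(0)=1$, and define on $\R^n$
\[
 f(y)=\sum_{k\ge1}a_k\,\chi(\kappa_ky_1)\cos(\kappa_ky_2).
\]
The second derivatives of the $k$-th term have local $L^p$ norm
$\lesssim a_k\kappa_k^{2-1/p}=k^{-2}$. So $f$ belongs to
$\mathcal C^1\cap W^{2,p}_{\rm loc}$. Let $\mu$ be the sum of the graph of $f$ and
the hyperplane $\{y_1=0\}$ of $\R^{n+1}\subset\R^{n+m}$. Then $\mu$ satisfies
$(H_p)$, and $\Sigma(\mu)$ is the graph of $f|\{y_1=0\}$.

On any interval of length $2\pi/\kappa_k$, the function
$\sum_ja_j\cos(\kappa_jt)$ differs from $a_k\cos(\kappa_kt)$ by an affine function
and an error $o(a_k)$. Suppose it agreed on a set of positive measure with a
function of class $\mathcal C^{1,\beta}$, $\beta>\alpha$. As
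$\kappa_k^{-1-\beta}=o(a_k)$, at a density point the cosine would be within $o(1)$
of an affine function on all but a vanishing fraction of a period. This is
impossible. By Fubini's theorem, no subset of $\Sigma(\mu)$ of positive measure
lies in an $n-1$ dimensional submanifold of class $\mathcal C^{1,\beta}$. In view
of the proof of (2), the rate in (1) cannot be improved to $r^{2\beta}$ either.
\end{remark}

\begin{remark}
If $H$ is merely bounded, Theorem \ref{thm:A} applies with every $\alpha<1$.
Whether $\Sigma(\mu)$ is rectifiable of class $\mathcal C^\infty$ for stationary
$\mu$ is left open, as is the range $p\le n$.
\end{remark}

\end{document}
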